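# A quasi-polynomial bound for the number of self-avoiding walks on the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c_n$ be the number of $n$-step self-avoiding walks on $\mathbb Z^2$, and let $\mu$ be the connective constant. We prove that $c_n\le \mu^n\exp(C(\log n)^3)$ for every $n\ge2$, together with lower bounds of the same form for bridges and polygons. All previous upper bounds on $c_n\mu^{-n}$ were stretched exponentials. The main new tool is an exact inequality between walks that make one U-turn and bridges, proved by combining planarity with linear algebra.

## 1. Introduction

Let $c_n$ count the $n$-step self-avoiding walks on $\mathbb Z^2$ from the origin, and let $\mu=\lim c_n^{1/n}$. Let $b_n$ count $n$-step bridges (defined in Section 2), and let $p_n$ count $n$-edge self-avoiding polygons up to translation. Concatenation arguments give $b_n,p_n\le\mu^n\le c_n$. Nienhuis [14] predicted that $c_n=n^{11/32+o(1)}\mu^n$.

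**Previous results.** The known upper bounds on $\mathbb Z^2$ are as follows.

| Source | Bound on $\log(c_n\mu^{-n})$ |
|---|---|
| Hammersley and Welsh, 1962 [5] | $O(n^{1/2})$ |
| Hutchcroft, 2018 [8], made quantitative in [1] | $o(n^{1/2})$ |
| Duminil-Copin, Ganguly, Hammond and Manolescu, 2020 [3] | $n^{1/2-\varepsilon}$ for any $\varepsilon<1/466$, on a set of $n$ of upper density one |
| Lu, December 2026 [11] | $o(n^{1/3})$ |

The argument of [5] also gives $b_n\ge\mu^ne^{-C\sqrt n}$, and hence a similar bound for polygons. To my knowledge, no lower bound better than a stretched exponential was known for all lengths in either case.

On $\mathbb Z^d$, Kesten [10] improved the Hammersley–Welsh bound for $d\ge3$, and Hara and Slade [6] proved $c_n\sim A\mu^n$ for $d\ge5$. On the honeycomb lattice, a polynomial bound was obtained conditionally in [3], and an unconditional one appears in the preprint [15]. Both honeycomb arguments use exact identities that are not available on $\mathbb Z^2$.

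**New results.** We replace the power of $n$ by a power of $\log n$.

**Theorem 1.** *There is a constant $C$ such that, for every $n\ge2$,*
$$
\mu^n e^{-C(\log n)^3}\le b_n\le\mu^n\le c_n\le\mu^n e^{C(\log n)^3}.
$$

In particular, a uniform $n$-step self-avoiding walk is a bridge with probability at least $e^{-2C(\log n)^3}$. The same lower bound holds for the probability that two independent such walks concatenate to a self-avoiding walk.

**Corollary 2.** *There is a constant $C$ such that:*

*(a) $p_n\ge\mu^ne^{-C(\log n)^3}$ for every even $n\ge4$;*

*(b) $\sum_{n\ge0}c_n\mu^{-n}e^{-tn}\le e^{C(\log(1/t))^3}$ for $0<t\le1/2$;*

*(c) $|c_{n+2}/c_n-\mu^2|\le Cn^{-1/2}(\log n)^{3/2}$ for every $n\ge2$.*

Part (c) improves the rate $n^{-1/3}$ in Kesten's ratio limit theorem [9]. Theorem 1 falls short of the conjectured polynomial bound on $c_n\mu^{-n}$, which remains open on $\mathbb Z^2$.

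**Idea of the proof.** Hammersley and Welsh unfold a walk into a bridge by reflecting it at successive extreme points. Their loss comes from having to record where the folds were.

Suppose that a bridge can be folded at either of two places without creating an intersection, with both folds turning to the same side. Under a mild topological condition, planarity shows that it can also be folded at both places at once, and the result is another bridge. So whenever unfolding is ambiguous, there are extra bridges to compensate. Theorem 3 makes this exact: there are no more U-turns of a given type than there are bridges.

As a consequence, a fold at scale $r$ costs only a factor $O(\log r)$. The heights between successive folds decrease, which gives a gain of about $(k/2)!$ for $k$ folds. Each scale therefore costs $\exp(O((\log n)^2))$, and there are $O(\log n)$ scales.

**Sources of ideas.** The branch decomposition is from [5], and irreducible bridges are from [9]. Lu [11] also groups branches of comparable height, uses the avoidance of neighbouring branches, and gains a factorial from their order. His estimate at a fold is a random-walk persistence bound, which is different from Theorem 3. Our reflections are pivot moves [13], and our double fold is related to the zigzags of [4]. Proving a counting inequality by an injective linear map is a classical device; see [16]. The signs we use are the standard anticommuting signs on a cube, as in [7].

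## 2. Preliminaries

A walk is a word in the steps $\mathsf N,\mathsf S,\mathsf E,\mathsf W$. It starts at the origin unless we place it elsewhere. We write $|w|$ for its length and $y(z)$ for the height of a point $z$. The *mirror image* $\overline w$ is obtained by exchanging $\mathsf N$ and $\mathsf S$.

A self-avoiding walk with vertices $z_0,\dots,z_n$ is a *half-space walk* if $y(z_i)>y(z_0)$ for all $i\ge1$. It is a *bridge* if
$$
y(z_0)<y(z_i)\le y(z_n)\qquad(1\le i\le n).
$$
The *height* of a bridge $\beta$ is $h(\beta)=y(z_n)-y(z_0)$. The empty word is a bridge of height zero. A concatenation of bridges is a bridge, so
$$
b_mb_n\le b_{m+n},\qquad b_n\le b_{n+1},\qquad b_n\le\mu^n. \tag{1}
$$
The last inequality follows from $b_n^k\le c_{nk}$. Similarly, $c_{m+n}\le c_mc_n$ gives $c_n\ge\mu^n$.

A nonempty bridge is *irreducible* if it is not a concatenation of two nonempty bridges. Every bridge factors uniquely into irreducible bridges: cut it at all times at which both resulting parts are bridges.

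Let $g_n$ count $n$-step half-space walks, with $g_0=1$. Cut a self-avoiding walk at its last lowest vertex, reverse the first part, and prefix a step $\mathsf N$ to that part. This gives
$$
c_n\le\sum_{m=0}^n g_{m+1}\,g_{n-m}. \tag{2}
$$

## 3. The U-turn inequality

A *U-turn* is a self-avoiding walk of the form
$$
u=\sigma\,\mathsf N X\mathsf S\,\overline\tau ,
$$
where $\sigma$ and $\tau$ are bridges, possibly empty, and $X\in\{\mathsf E,\mathsf W\}$. The step $X$ is the only edge in the top row, so $u$ determines $(\sigma,X,\tau)$. The *leg heights* of $u$ are $h(\sigma)+1$ and $h(\tau)+1$. Its *type* is $(X,s,s')$, where $s,s'\in\{1,2,4,\dots\}$ are defined by
$$
h(\sigma)+1\in[s,2s),\qquad h(\tau)+1\in[s',2s').
$$

An *escape path* from an endpoint $z$ of $u$ is an infinite self-avoiding lattice path that starts at $z$, meets $u$ only at $z$, never goes higher than $z$, and eventually takes only $\mathsf S$ steps. We call $u$ *open* if each of its two endpoints has an escape path. The two escape paths may intersect each other.

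**Theorem 3.** *Fix a type $(X,s,s')$ and put $s^*=\max(s,s')$. For every $n$, the number of open U-turns of this type and of length $n$ is at most the number of bridges of length $n$ with height in $[s^*,4s^*)$.*

By left–right symmetry, we assume $X=\mathsf E$ throughout the proof.

### 3.1 Pivots and marks

Every U-turn and every nonempty bridge begins with $\mathsf N$. A word beginning with $\mathsf N$ can be written uniquely as
$$
w=V_0R_1V_1R_2\cdots R_MV_MR_{M+1},
$$
where $V_0=\mathsf N$, each $V_i$ is a vertical step, and each *run* $R_i$ is a possibly empty word in $\mathsf E,\mathsf W$. Call $(R_1,\dots,R_{M+1})$ the *skeleton* of $w$. It determines $|w|$.

Fix a skeleton. Let $\mathcal U$ be the set of open U-turns of type $(\mathsf E,s,s')$ with this skeleton. Let $\mathcal B$ be the set of bridges with this skeleton and with height in $[s^*,4s^*)$. It suffices to show that $|\mathcal U|\le|\mathcal B|$. We may assume that $\mathcal U$ is nonempty, so $M\ge1$.

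For $1\le i\le M$, the *head* of $w$ at $i$ is the part before $R_i$, and the *tail* at $i$ is the part after $R_i$. The *pivot* $w^i$ is obtained by replacing the tail at $i$ with its mirror image. Pivots preserve the skeleton, but not necessarily self-avoidance. They are commuting involutions, and we write $w^{ij}=(w^i)^j$.

Suppose that $R_i$ consists of one or more $\mathsf E$ steps. Then we call $i$

* a *head mark* of $w$ if the head at $i$ ends at a height in $[s,2s)$, and its internal vertices have heights strictly between those of its two endpoints;
* a *tail mark* of $w$ if the tail at $i$, or its mirror image, is a bridge with height in $[s',2s')$.

No other index is a mark. A pivot at an index $\ge i$ does not change the head at $i$. A pivot at an index $\le j$ mirrors the entire tail at $j$. This gives the following invariance.

**(M)** *If $i\le j$, and $i$ is a head mark and $j$ a tail mark of $w$, then the same is true for $w^i$, $w^j$ and $w^{ij}$.*

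For $u\in\mathcal U$, let $t(u)$ be the index of the run in its top row.

**Lemma 4.** *Let $u\in\mathcal U$. At every tail mark of $u$, the tail is the mirror image of a bridge. The index $t(u)$ is the unique index that is both a head mark and a tail mark. Moreover, $u^{t(u)}\in\mathcal B$.*

*Proof.* Write $u=\sigma\,\mathsf{NES}\,\overline\tau$ and $t=t(u)$. By the definitions, $t$ is a mark of both kinds. The word $u^t=\sigma\,\mathsf{NEN}\,\tau$ is a bridge with height in $[s+s',2s+2s')$, so it belongs to $\mathcal B$.

For $i\le t$, the tail at $i$ is not a bridge, because the last vertex of $u$ is lower than $R_t$. For $i>t$, it is not a bridge because the last vertex of $u$ is a lowest vertex of $\overline\tau$. Thus the tail at a tail mark $i$ is a mirrored bridge. It stays strictly below $R_i$ after its first vertex, which forces $i\ge t$.

At a head mark $i$, the run $R_i$ is strictly higher than all earlier vertices, which forces $i\le t$. ∎

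### 3.2 Completing a square

The next lemma is the only place where planar topology is used.

**Lemma 5.** *Let $i<j$. Suppose that $u$ and $u^{ij}$ belong to $\mathcal U$, and that $i$ is a head mark and $j$ a tail mark of $u$. Then $u^i$ and $u^j$ belong to $\mathcal B$.*

*Proof.* Let $\eta$ be the part of $u$ from the first vertex $p$ of $R_i$ to the last vertex $q$ of $R_j$. Exchanging the roles of $u$ and $u^{ij}$ mirrors $\eta$, and changes neither the hypotheses nor the conclusion. So we may assume that
$$
d:=y(q)-y(p)\ge0.
$$

Regard the walks as curves in the plane, and write $u=A^-\eta\,C^-$. Let $A^+$ be the reflection of $A^-$ in the horizontal line through $p$. Let $C^+$ be the reflection of $C^-$ in the horizontal line through $q$. Schematically:

```
   A+                     C+
   |                      |
   |             ...--->  q
   |        eta           |
   p  --->...             |
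   |                      |
   A-                     C-
```

Then $u^j=A^-\eta\,C^+$. The words $u^i$ and $u^{ij}$ are the mirror images of $A^+\eta\,C^-$ and $A^+\eta\,C^+$, respectively. In particular, both $A^-\eta\,C^-$ and $A^+\eta\,C^+$ are self-avoiding.

The curve $A^-\setminus\{p\}$ lies strictly below $p$. Its starting point is its unique lowest point, at height $y(p)-h$ for some $h\in[s,2s)$. By Lemma 4, $C^-\setminus\{q\}$ lies strictly below $q$. It ends at its minimal height $y(q)-h'$, for some $h'\in[s',2s')$.

*Step 1: heights.* The top of $u$ is less than $2s$ above the starting point of $u$, and less than $2s'$ above its last point. Hence every $z\in\eta$ satisfies
$$
y(z)-y(p)<s\le h,\qquad y(z)-y(q)<s'\le h'.
$$
The same argument applies to $u^{ij}$, whose middle part is $\overline\eta$. Therefore
$$
|y(z)-y(p)|<h,\qquad |y(z)-y(q)|<h'\qquad(z\in\eta). \tag{3}
$$

By (3), all vertices of $A^-\eta\,C^+$ after the first are strictly higher than the first and no higher than the last. Likewise, all vertices of $A^+\eta\,C^-$ after the first are strictly lower than the first and no lower than the last. So $u^j$ and $u^i$ satisfy the height inequalities in the definition of a bridge.

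Their heights are $h+h'+d$ and $h+h'-d$. We have $d<\min(h,h')$ by (3). Also $h+d<2s$, because $q$ is a vertex of $u$. Both heights therefore lie in $[s^*,4s^*)$.

*Step 2: $u^j$ is self-avoiding.* The paths $A^-\eta$ and $\eta\,C^+$ are self-avoiding. The curve $A^-\setminus\{p\}$ is strictly below height $y(p)$, whereas $C^+\setminus\{q\}$ is strictly above height $y(q)\ge y(p)$. So $A^-\eta\,C^+$ is self-avoiding.

*Step 3: $u^i$ is self-avoiding.* The paths $A^+\eta$ and $\eta\,C^-$ are self-avoiding. It remains to show that $A^+\setminus\{p\}$ and $C^-\setminus\{q\}$ are disjoint.

Since $u$ is open, its starting point has an escape path $G^-$. This path meets $A^-\eta\,C^-$ only at that point, and stays at heights $\le y(p)-h$.

Since $u^{ij}$ is open, its last point has an escape path. Reflecting it gives a path $G^+$ from the last point of $C^+$. This path meets $A^+\eta\,C^+$ only at that point, stays at heights $\ge y(q)+h'$, and eventually goes straight north.

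Let $\Gamma$ follow $G^-$ backwards, then $A^-\eta\,C^+$, then $G^+$. By Step 2 and the properties just listed, $\Gamma$ is a simple curve whose two ends are vertical rays. By the Jordan curve theorem, its complement has two components, one on its left and one on its right.

The connected set $A^+\setminus\{p\}$ avoids $\Gamma$. Indeed, it avoids $\eta$, $C^+$ and $G^+$ by the above, and it is strictly higher than $A^-$ and $G^-$. At $p$, the curve $\Gamma$ arrives from the south and leaves to the east, while $A^+$ uses the edge north of $p$. So $A^+\setminus\{p\}$ lies on the left of $\Gamma$.

Similarly, the connected set $C^-\setminus\{q\}$ avoids $G^-$, $A^-$ and $\eta$, and it is strictly lower than $C^+$ and $G^+$. At $q$, the curve $\Gamma$ arrives from the west and leaves to the north, while $C^-$ uses the edge south of $q$. So $C^-\setminus\{q\}$ lies on the right of $\Gamma$.

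The two sets are therefore disjoint. ∎

### 3.3 Proof of Theorem 3

We construct an injective linear map $\mathbb R^{\mathcal U}\to\mathbb R^{\mathcal B}$. Give both spaces the standard inner product, and extend each $f\in\mathbb R^{\mathcal U}$ by zero to all words.

For a word $w$ with our skeleton, put $\epsilon_j(w)=1$ if $V_{j-1}=\mathsf N$, and $\epsilon_j(w)=-1$ if $V_{j-1}=\mathsf S$. For $1\le i,j\le M$, define linear maps $H_i,T_j:\mathbb R^{\mathcal U}\to\mathbb R^{\mathcal B}$ by
$$
\begin{aligned}
(H_if)(\beta)&=\mathbf 1\{i\text{ is a head mark of }\beta\}\,f(\beta^i),\\
(T_jf)(\beta)&=\mathbf 1\{j\text{ is a tail mark of }\beta\}\,\epsilon_j(\beta)\,f(\beta^j).
\end{aligned}
$$
Pivots are injective, so each of these maps has norm at most one. Hence
$$
|\langle H_if,T_jf\rangle|\le\|f\|^2\qquad\text{for all } i,j. \tag{4}
$$

Let $\mathcal B_{ij}$ be the set of $\beta\in\mathcal B$ for which $i$ is a head mark, $j$ is a tail mark, and $\beta^i,\beta^j\in\mathcal U$. Then
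$$
\langle H_if,T_jf\rangle=\sum_{\beta\in\mathcal B_{ij}}\epsilon_j(\beta)f(\beta^i)f(\beta^j).
$$

*The case $i=j$.* By (M) and Lemma 4, the map $\beta\mapsto\beta^i$ is a bijection from $\mathcal B_{ii}$ onto $\{u\in\mathcal U:t(u)=i\}$. At a head mark $i$ we have $V_{i-1}=\mathsf N$, so $\epsilon_i(\beta)=1$. Thus
$$
\sum_{i=1}^M\langle H_if,T_if\rangle=\|f\|^2. \tag{5}
$$

*The case $i<j$.* Let $\beta\in\mathcal B_{ij}$. By (M), Lemma 5 applies to $u=\beta^i$, and it gives $\beta^{ij}\in\mathcal B$. Moreover, $(\beta^{ij})^i=\beta^j$ and $(\beta^{ij})^j=\beta^i$. Using (M) again, we see that $\beta\mapsto\beta^{ij}$ is an involution of $\mathcal B_{ij}$ that preserves the product $f(\beta^i)f(\beta^j)$.

The step $V_{j-1}$ is reversed by the pivot at $i$ and unchanged by the pivot at $j$. So the involution reverses $\epsilon_j$, and the terms cancel in pairs:
$$
\langle H_if,T_jf\rangle=0\qquad(i<j). \tag{6}
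$$

*The case $i>j$.* We suppress these terms by a choice of coefficients. Put $\delta=1/(2M^2)$ and
$$
H=\sum_{i=1}^M\delta^{\,i}H_i,\qquad T=\sum_{j=1}^M\delta^{-j}T_j .
$$
By (4), (5) and (6),
$$
\langle Hf,Tf\rangle=\|f\|^2+\sum_{i>j}\delta^{\,i-j}\langle H_if,T_jf\rangle\ge(1-M^2\delta)\|f\|^2=\tfrac12\|f\|^2 .
$$
Thus $Hf=0$ implies $f=0$, and so $|\mathcal U|\le|\mathcal B|$. Summing over skeletons proves Theorem 3. ∎

### 3.4 Encoding U-turns as bridges

For every type and every length, fix an injection whose existence is guaranteed by Theorem 3. Together these define a length-preserving map $\Phi$ from open U-turns to bridges.

**Lemma 6.** *Let $r\ge1$ be real, and restrict $\Phi$ to open U-turns whose leg heights are both less than $r+1$. Then every image has height less than $8r$, and every bridge has at most $8\log_2(4r)$ preimages.*

*Proof.* For these U-turns $s^*<2r$, which gives the height bound. The height of the image leaves at most two choices for $s^*$. For each, there are $2\log_2s^*+1$ choices of $(s,s')$ and two choices of $X$. The type and the image determine the U-turn. Finally, $4(2\log_2(2r)+1)\le8\log_2(4r)$. ∎

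## 4. Many folds at one scale

A *chain of order $k\ge1$* is a sequence
$$
(\omega_1,X_1,\omega_2,\dots,X_{k-1},\omega_k)
$$
with the following properties:

* the $\omega_j$ are nonempty bridges with $h(\omega_1)>\dots>h(\omega_k)$;
* for $j<k$, we have $X_j\in\{\mathsf E,\mathsf W\}$, and $\omega_jX_j\overline{\omega_{j+1}}$ is self-avoiding.

Its *length* is $k-1+\sum_j|\omega_j|$. For real $r\ge1$, it is an *$r$-chain* if every $h(\omega_j)$ lies in $[r,3r/2)$.

**Proposition 7.** *The number of $r$-chains of order $k$ and length $\ell$ is at most*
$$
\frac{\bigl(160\log_2(4r)\bigr)^k}{\lfloor (k-1)/2\rfloor!}\;b_{\ell+2k-2}.
$$

*Proof.* We split a chain into open U-turns separated by irreducible bridges. We permute these pieces to gain the factorial, and then apply $\Phi$.

*Step 1: splitting each bridge.* Let $\omega$ be a bridge of height $h\in[r,3r/2)$. Call a factorization $\omega=\tau P\sigma$ into bridges *central* if $P$ is irreducible and $h(\tau),h(\sigma)<r$.

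The height intervals of the irreducible factors of $\omega$ cover $[0,h]$. A factor gives a central factorization exactly when its interval meets $(h-r,r)$. This last interval has length greater than $r/2$. Hence
$$
\sum_{\omega=\tau P\sigma\ \text{central}}\frac{2h(P)}r\ge1. \tag{7}
$$

*Step 2: the U-turns are open.* Take an $r$-chain and a central factorization $\omega_j=\tau_jP_j\sigma_j$ for each $j$. For $j<k$, the walk
$$
\omega_j\,\mathsf NX_j\mathsf S\,\overline{\omega_{j+1}}
$$
is self-avoiding. Indeed, it is obtained from $\omega_jX_j\overline{\omega_{j+1}}$ by adding two vertices above the top row. Its subwalk
$$
u_j=\sigma_j\,\mathsf NX_j\mathsf S\,\overline{\tau_{j+1}} \tag{8}
$$
is a U-turn with both leg heights less than $r+1$.

From the first point of $u_j$, follow $\tau_jP_j$ backwards and then go straight south. From the last point of $u_j$, follow $\overline{P_{j+1}\sigma_{j+1}}$ and then go straight south. Neither path rises above its starting point. In each case the finite part meets $u_j$ only at its starting point. That part ends at its own minimal height, at least $r+1$ below the top of $u_j$, and therefore below all of $u_j$. So these are escape paths, and $u_j$ is open.

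*Step 3: the factorial.* Define a *configuration* to be any tuple
$$
(\tau_1,P_1,u_1,P_2,u_2,\dots,u_{k-1},P_k,\sigma_k)
$$
of total length $\ell+2k-2$ in which

* $\tau_1$ and $\sigma_k$ are bridges of height less than $r$;
* each $P_j$ is an irreducible bridge of height less than $3r/2$;
* each $u_j$ is an open U-turn with both leg heights less than $r+1$.

No avoidance condition is imposed between different entries. Give the configuration the weight $\prod_{j=1}^k 2h(P_j)/r$, and let $Z$ be the total weight of all configurations.

In any configuration, (8) determines the remaining $\sigma_j$, $X_j$ and $\tau_j$. Put $h_j=h(\tau_j)+h(P_j)+h(\sigma_j)$ and $m=\lfloor(k-1)/2\rfloor$. Call the configuration *sorted* if $h_2>h_4>\dots>h_{2m}$.

By Step 2, an $r$-chain of order $k$ and length $\ell$, together with a choice of central factorizations, gives a sorted configuration. The chain and the factorizations can be recovered from it. By (7), the number of these chains is at most the total weight of the sorted configurations.

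For $1\le i\le m$, the number $h_{2i}$ depends only on the triple $(u_{2i-1},P_{2i},u_{2i})$. These $m$ triples occupy disjoint positions in the tuple. Permuting them produces a configuration of the same weight. If the original configuration is sorted, then both it and the permutation can be recovered from the result. So the number of chains is at most $Z/m!$.

*Step 4: bounding $Z$.* Map each configuration to the bridge
$$
\beta=\tau_1P_1\,\Phi(u_1)\,P_2\,\Phi(u_2)\cdots\Phi(u_{k-1})\,P_k\sigma_k ,
$$
which has length $\ell+2k-2$. Fix $\beta$, and let $Q_1Q_2\cdots Q_L$ be its irreducible factorization. We bound the total weight of its preimages.

By uniqueness of the factorization, each preimage specifies indices $0=i_0<i_1<\dots<i_k$ such that $P_j$ is the factor $Q_{i_j}$. By Lemma 6,
$$
h(Q_{i_{j-1}+1})+\dots+h(Q_{i_j})<8r+\tfrac32r<10r\qquad(1\le j\le k).
$$
For a given $i_{j-1}$, the sum of $2h(Q_{i_j})/r$ over all $i_j$ satisfying this inequality is at most $20$. Summing successively over $i_k,\dots,i_1$, we find that the possible index sequences have total weight at most $20^k$.

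The indices determine $\tau_1$, $\sigma_k$, every $P_j$ and every $\Phi(u_j)$. By Lemma 6, there are then at most $8\log_2(4r)$ choices for each $u_j$. Hence
$$
Z\le20^k\bigl(8\log_2(4r)\bigr)^{k-1}b_{\ell+2k-2},
$$
and the proposition follows. ∎

## 5. Proof of Theorem 1

**From walks to chains.** We use the Hammersley–Welsh decomposition. Cut a nonempty half-space walk at its last highest vertex. Cut the remainder at its last lowest vertex, and continue alternately until the walk ends. After every second piece is mirrored, the pieces are nonempty bridges $B_1,\dots,B_k$.

Their heights strictly decrease, because the walk never returns to the row in which a piece started. For $j<k$, the last step of $B_j$ is horizontal. It cannot be $\mathsf S$, since $B_j$ is a bridge. It cannot be $\mathsf N$, since the first step of $\overline{B_{j+1}}$ would retrace it.

Write $B_j=\omega_jX_j$ for $j<k$, where $X_j$ is this last step, and put $\omega_k=B_k$. Then $(\omega_1,X_1,\dots,\omega_k)$ is a chain. It has the same length as the walk, and it determines the walk.

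**Summing over scales.** Fix $n\ge2$ and put
$$
J=\lfloor\log_{3/2}(n+1)\rfloor+1,\qquad D=160\log_2(4n+4),
$$
$$
a_0=1,\qquad a_k=\frac{D^k}{\lfloor(k-1)/2\rfloor!}\quad(k\ge1).
$$
Let $r_i=(3/2)^{i-1}$ for $1\le i\le J$. Each $r_i$ is at most $n+1$, and the disjoint intervals $[r_i,3r_i/2)$ cover $[1,n+1]$.

Consider the chain of a half-space walk of length $m\le n+1$. Its bridges with heights in $[r_i,3r_i/2)$ are consecutive. If there are any, they form an $r_i$-chain of some order $k_i$ and length $\ell_i$. Otherwise put $k_i=\ell_i=0$. We have $\sum_i\ell_i\le m$. The walk is determined by these subchains and the fewer than $J$ letters $X_j$ between them.

There are at most $(n+2)^J$ choices of the $\ell_i$ and at most $2^J$ choices of the letters. Write $\mathbf k=(k_i)$ and $|\mathbf k|=\sum_ik_i$. Proposition 7 and (1) give
$$
g_m\le(2n+4)^J\sum_{\mathbf k\in\mathbb Z_{\ge0}^{J}}\Bigl(\prod_ia_{k_i}\Bigr)\,b_{m+2|\mathbf k|}.
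$$
This also holds for $m=0$. Substituting into (2) and using (1) again, we obtain
$$
c_n\le(n+1)(2n+4)^{2J}\sum_{\mathbf k\in\mathbb Z_{\ge0}^{2J}}\Bigl(\prod_ia_{k_i}\Bigr)\,b_{n+1+2|\mathbf k|}. \tag{9}
$$

Define
$$
\theta_n=\max_{j\ge0}\,(e\mu)^{-j}b_{n+j}.
$$
By (1), this maximum exists and $\theta_n\le\mu^n$. In (9) we use the bound $b_{n+1+2|\mathbf k|}\le(e\mu)^{1+2|\mathbf k|}\theta_n$, after which the sum factorizes. With $x=e^2\mu^2D\ge2$,
$$
\sum_{k\ge0}a_k(e\mu)^{2k}=1+(x+x^2)e^{x^2}\le e^{2x^2}.
$$
Both $J$ and $x$ are $O(\log n)$. So there is a constant $K$ such that, for all $n\ge2$,
$$
c_n\le e\mu\,(n+1)(2n+4)^{2J}e^{4Jx^2}\,\theta_n\le e^{K(\log n)^3}\theta_n. \tag{10}
$$
Since $\theta_n\le\mu^n$, this proves the upper bound on $c_n$.

**The lower bound on bridges.** Let $j$ attain the maximum in $\theta_n$. By (10),
$$
\mu^n\le c_n\le e^{K(\log n)^3}(e\mu)^{-j}b_{n+j}.
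$$
Since $b_{n+j}\le\mu^{n+j}$, this forces $j\le K(\log n)^3$. It also gives $b_{n+j}\ge\mu^ne^{-K(\log n)^3}$.

Given a large $N$, take $n=N-\lceil K(\log N)^3\rceil$. Then $n+j\le N$, so (1) gives
$$
b_N\ge b_{n+j}\ge\mu^{\,N-K(\log N)^3-1}\,e^{-K(\log N)^3}.
$$
This is the required bound for large $N$. Enlarging the constant covers the finitely many remaining $N\ge2$. ∎

## 6. Proof of Corollary 2

**(a)** We use the classical construction of a polygon from two bridges. In the form stated in [3, Section 1.4], which is derived from [2, Theorem 2.9], it gives
$$
p_{2m+2}\ge\frac{b_m^2}{4(2m+1)\,m\,(m+1)^3}\qquad(m\ge1).
$$
Insert the lower bound on $b_m$ from Theorem 1. The case $n=4$ is covered by enlarging the constant.

**(b)** Let $C$ be the constant of Theorem 1. For $2\le n\le t^{-2}$, we have $C(\log n)^3\le8C(\log(1/t))^3$. For $n>t^{-2}$, we have $tn>\sqrt n$, so $C(\log n)^3-tn/2$ is bounded above by a constant. Therefore, for all $n\ge0$,
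$$
c_n\mu^{-n}e^{-tn}\le C'e^{8C(\log(1/t))^3}e^{-tn/2}.
$$
Now sum over $n$, using $\sum_ne^{-tn/2}=O(1/t)$.

**(c)** Put $\phi_n=c_{n+2}/c_n$. Kesten [9] proved that $\phi_n\to\mu^2$, and that there is a constant $A>0$ with
$$
\phi_n\phi_{n+2}\ge\phi_n^2-A/n
$$
for all large $n$; see [12, Section 7.3]. Hence $\phi_{n+2}\ge\phi_n-A/n$ for all large $n$. We follow Kesten's deduction of a rate, with Theorem 1 in place of the Hammersley–Welsh bound.

Let $\Delta=|\phi_n-\mu^2|$ and $m=\lfloor\Delta n/(4A)\rfloor$. For large $n$ we have $\Delta\le1$ and $2m\le n/2$.

If $\phi_n\ge\mu^2$, then $\phi_{n+2i}\ge\mu^2+\Delta/2$ for $0\le i\le m$. By Theorem 1,
$$
\Bigl(1+\frac{\Delta}{2\mu^2}\Bigr)^m\le\frac{c_{n+2m}}{\mu^{2m}c_n}\le e^{C(\log(2n))^3}.
$$
If $\phi_n<\mu^2$, then $\phi_{n-2i}\le\phi_n+2Ai/n\le\mu^2-\Delta/2$ for $0\le i\le m$. By Theorem 1,
$$
\Bigl(1-\frac{\Delta}{2\mu^2}\Bigr)^m\ge\frac{c_n}{\mu^{2m}c_{n-2m}}\ge e^{-C(\log n)^3}.
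$$
In both cases $m\Delta=O((\log n)^3)$. Thus $\Delta^2n/(4A)\le(m+1)\Delta=O((\log n)^3)$, which proves (c). ∎
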